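\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheoremstyle{plainbold}{\medskipamount}{\medskipamount}{}{}{\bfseries}{:}{ }{}
\theoremstyle{plainbold}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\pfof}[1]{\noindent{\bf Proof of #1: }}
\newcommand{\epf}{\ \rule{5pt}{5pt}\par\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Av}{\operatorname{\sf Av}}
\newcommand{\tr}{\operatorname{tr}}
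\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{center}
{\LARGE\bf Holomorphic vector bundles on quotients\\[2mm]
of complex semisimple Lie groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small
\begin{center}
\begin{minipage}{0.85\linewidth}
{\bf Abstract}\\
Let $M=\Gamma\backslash G$ be a compact quotient of a simply connected
complex semisimple Lie group by a lattice. We show that all holomorphic
vector bundles on $M$ are flat if and only if $\Gamma$ has no factor which is
a lattice in $SL(2,\C)$. In this case every reflexive sheaf on $M$ is locally
free, every exact sequence of vector bundles splits, and there are only
finitely many vector bundles of each rank. The proof is based on averaging
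the second Chern form of a Hermitian-Einstein metric.
\end{minipage}
\end{center}
}

\tableofcontents

\section{Introduction}

\subsection{Parallelizable manifolds: definition and basic properties}

A compact complex manifold is called {\bf parallelizable} if its tangent
bundle is holomorphically trivial. By a theorem of Wang (\cite{Wang}), it has
the form $M=\Gamma\backslash G$, where $G$ is a simply connected complex Lie
group and $\Gamma$ a cocompact lattice, and it is K\"ahler only when it is a
torus. Throughout this paper $G$ is semisimple. Every such group has
cocompact lattices (\cite{Borel}).

These manifolds are very far from algebraic ones. They contain no
hypersurfaces (\cite{HM}), and their subvarieties are subject to strong
restrictions (\cite{HW}). Raghunathan proved that $M$ is rigid when $G$ has no
factor $SL(2,\C)$ (\cite{Rag66}), while Ghys described the deformations which
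occur for $G=SL(2,\C)$ (\cite{Ghys}).

A representation $\rho:\Gamma\to GL(V)$ defines a holomorphic vector bundle
$E_\rho=\Gamma\backslash(G\times V)$ on $M$. Bundles of this form are called
{\bf flat}. The right action of $G$ on $M$ lifts to $E_\rho$. In particular,
$E_\rho$ is {\bf homogeneous}, that is, isomorphic to all its translates.

Homogeneous bundles on tori were classified by Matsushima and Morimoto
(\cite{Mat59}, \cite{Mor}). On general parallelizable manifolds, line bundles,
flat bundles and homogeneous bundles were studied in detail by Winkelmann
(\cite{Win}). Biswas showed that the homogeneous bundles are exactly those
with a holomorphic connection (\cite{Bis}), and Biswas, Dumitrescu and Lehn
proved that $E_\rho$ is a sum of copies of one stable bundle when $\rho$ is
irreducible (\cite{BDL}).

In higher rank, these results start from a bundle which is already known to be
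flat or homogeneous. They leave open the problem of classifying all
holomorphic vector bundles on $M$, and even the question whether any other
bundles exist. We answer this question for every $G$ and $\Gamma$, and we
classify the bundles whenever the answer is negative. To our knowledge, the
answer was not known for any lattice of the following kind.

\begin{definition}
A lattice $\Gamma\subset G$ is {\bf of higher rank} if its projection to each
simple factor of $G$ isomorphic to $SL(2,\C)$ is dense.
\end{definition}

Recall that $G$ splits as a product of groups which meet $\Gamma$ in
irreducible lattices, and that the product of these lattices has finite index
in $\Gamma$ (\cite[Chapter V]{Rag72}). The lattice $\Gamma$ is of higher rank
exactly when none of these groups is $SL(2,\C)$. Otherwise, $\Gamma$ projects
onto a cocompact lattice in some factor $SL(2,\C)$. Thus all lattices in
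$SL(m,\C)$, $m\geq 3$, are of higher rank, and so are irreducible lattices in
$SL(2,\C)\times SL(2,\C)$.

\begin{theorem}\label{main}
Let $G$ be a simply connected complex semisimple Lie group, $\Gamma$ a
cocompact lattice, and $M=\Gamma\backslash G$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\Gamma$ is of higher rank.
\item[(ii)] Every reflexive coherent sheaf on $M$ is a flat vector bundle.
\item[(iii)] Every holomorphic vector bundle on $M$ is homogeneous.
\end{enumerate}
\end{theorem}

\pf See Subsection \ref{sub:averaging}.\epf

\subsection{Vector bundles and representations of the lattice}

The representations of $\Gamma$ are controlled by the following consequence of
superrigidity.

\begin{theorem}\label{margulis}
(Margulis, \cite[Chapter IX]{Mar}) Let $\Gamma$ be of higher rank. Then every
finite-dimensional complex representation $V$ of $\Gamma$ is completely
reducible. Equivalently, $H^1(\Gamma,V)=0$ for all such $V$.
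\end{theorem}

Margulis states this for irreducible lattices in groups of real rank at least
two. Complete reducibility passes to finite products and to overgroups of
finite index, which gives the form above.

\begin{definition}
A torsion-free coherent sheaf of rank $r>0$ is {\bf irreducible} if it has no
coherent subsheaf of rank $r'$ with $0<r'<r$.
\end{definition}

\begin{theorem}\label{structure}
Let $\Gamma$ be of higher rank. Then every reflexive sheaf on $M$ is a direct
sum of irreducible flat vector bundles, and $H^1(M,E)=0$ for every holomorphic
vector bundle $E$.
\end{theorem}

\pf See Subsection \ref{sub:averaging}.\epf

Since $M$ has no hypersurfaces, a non-zero morphism between irreducible vector
bundles is an isomorphism, and the endomorphisms of an irreducible bundle are
scalars. This leads to the classification.

\begin{corollary}\label{classification}
Let $\Gamma$ be of higher rank. Each irreducible vector bundle $E$ on $M$ has
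the form $E_{\rho(E)}$ for a unique representation $\rho(E)$. On isomorphism
classes, the map $(E,W)\mapsto\rho(E)\otimes W|_\Gamma$ is a bijection
\[
\left\{\begin{array}{c}\text{irreducible}\\ \text{bundles on }M\end{array}\right\}
\times
\left\{\begin{array}{c}\text{irreducible holomorphic}\\
\text{representations of }G\end{array}\right\}
\longrightarrow
\left\{\begin{array}{c}\text{irreducible}\\
\text{representations of }\Gamma\end{array}\right\}.
\]
There are only finitely many holomorphic vector bundles of each rank on $M$.
\end{corollary}

\pf Representations of $\Gamma$ are the same as $G$-equivariant holomorphic
bundles on $M$. An irreducible bundle $E$ has an equivariant structure by
Theorem \ref{structure}. Two such structures differ by a character of $G$,
hence coincide. For any equivariant bundle $B$, Theorem \ref{structure} gives an
equivariant isomorphism $B=\bigoplus_E E\otimes\Hom(E,B)$, where $\Hom(E,B)$ is
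a holomorphic representation of $G$. The equivariant morphisms from
$E\otimes W$ to $E'\otimes W'$ form the space
$\Hom(E,E')\otimes\Hom_G(W,W')$. This gives the bijection.

By Theorem \ref{margulis} and Weil's rigidity criterion
(\cite[Chapter VI]{Rag72}), every conjugacy class is open in the affine variety
$\Hom(\Gamma,GL(r,\C))$. Therefore there are finitely many of them.\epf

\begin{corollary}
Let $\Gamma$ be of higher rank, and $H$ any complex Lie group. Then every
holomorphic principal $H$-bundle $P$ on $M$ admits a flat holomorphic
connection.
\end{corollary}

\pf The Atiyah class of $P$ lies in $H^1(M,\Omega^1_M\otimes\ad P)=0$.
It remains to apply Claim \ref{levi}.\epf

\begin{corollary}
Let $\Gamma$ be of higher rank. Then every morphism of vector bundles on $M$
has constant rank. A coherent sheaf which is not locally free is never the
cokernel of such a morphism.
\end{corollary}

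\pf After decomposing both bundles into irreducible ones, the morphism is given
by constant matrices.\epf

\begin{remark}
The closest analogues known to us concern very general tori of dimension at
least three. Voisin showed that on such tori locally free resolutions need not
exist (\cite{Voi}), and Verbitsky that reflexive sheaves are locally free
(\cite{Ver08}). There the second Chern class vanishes for Hodge-theoretic
reasons, and the Bogomolov-L\"ubke inequality forces stable bundles to be
unitary and flat. On $M$ this conclusion is false (Example \ref{anti}).
\end{remark}

\begin{remark}
Our method comes from the work of Fino, Grantcharov and Verbitsky on
nilmanifolds (\cite{FGV}). They average the positive closed $(1,1)$-current
attached to the meromorphic functions, find the null-space of the result by a
Lie algebra computation, and use positivity to return to the original current.
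We apply the same scheme to the closed $(2,2)$-form $\tr(\Theta\wedge\Theta)$,
where $\Theta$ is the curvature of a Hermitian-Einstein metric. Its average
vanishes on the kernel of the bracket $\Lambda^2\g\to\g$. The main new point is
that its trace over this kernel is non-negative at each point, and that the
vanishing of this trace produces a holomorphic connection.

A degenerate version of L\"ubke's inequality was used by Verbitsky on elliptic
fibrations (\cite{Ver05}). Our inequality is also close in spirit to the Bochner
formulas of Matsushima (\cite{Mat62}) and of Mok, Siu and Yeung (\cite{MSY}).
\end{remark}

\section{The averaging formalism}\label{sec:av}

Let $\g$ be the Lie algebra of $G$, $n=\dim_\C\g$, and $\mathfrak k$ a compact
real form of $\g$. Choose a basis $e_1,\dots,e_n$ of $\mathfrak k$ which is
orthonormal for minus the Killing form, with each $e_a$ in a simple factor.
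The structure constants, defined by $[e_a,e_b]=\sum_m c_{abm}e_m$, are real and
totally skew, and
\begin{equation}\label{norm}
\sum_{a,b}c_{abm}c_{abl}=\delta_{ml}.
\end{equation}
The $e_a$ define left-invariant holomorphic vector fields $Z_a$, which descend
to $M$. The fields $Z_a$ and the fields $\bar Z_a$ both have structure constants
$c_{abm}$, and $[Z_a,\bar Z_b]=0$. Let $\theta^a$ be the dual $(1,0)$-forms, and
$\omega=\ii\sum\theta^a\wedge\bar\theta^a$. We write $\Lambda$ for the trace of a
$(1,1)$-form with respect to $\omega$, and $dv$ for the invariant volume form of
total mass one. The operator
\[
\Delta=\Lambda\,\ii\partial\db=\sum_a Z_a\bar Z_a
\]
is a positive multiple of $\operatorname{div}\operatorname{grad}$, because $G$ is
unimodular.

A form on $M$ is {\bf invariant} if it has constant coefficients in the frame
$\theta^a,\bar\theta^a$. The {\bf average} of a current $T$ is the invariant form
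$\Av(T)$ such that
\[
\int_M\Av(T)\wedge\gamma=\langle T,\gamma\rangle
\quad\text{for all invariant forms }\gamma.
\]
For a smooth form, this amounts to integrating its coefficients over $M$, as in
\cite{Bel} and \cite{FGV}. The map $\Av$ preserves the bidegree, and it commutes
with $d$ by Stokes' theorem.

Let $N\subset\Lambda^2\g$ be the kernel of the bracket $\Lambda^2\g\to\g$. We
give $\Lambda^2\g$ the Hermitian product for which the $e_a\wedge e_b$, $a<b$,
are orthonormal, and identify $\g$ with $T^{1,0}M$ at each point. For a 4-form
$\Psi$ put
\[
\tau(\Psi)=\sum_\nu\Psi(\nu,\bar\nu),
\]
where $\nu$ runs through an orthonormal basis of $N$. Let $\Omega$ be the
invariant $(n-2,n-2)$-form such that $\Psi\wedge\Omega=\tau(\Psi)\,dv$ for all
$\Psi$.

\begin{proposition}\label{average}
(a) The average of a closed $(1,1)$-current is zero.

(b) The form $\Omega$ is closed, and $\langle T,\Omega\rangle=0$ for every closed
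$(2,2)$-current $T$.
\end{proposition}

\pf The invariant $(p,q)$-forms are the elements of
$\Lambda^p\g^*\otimes\Lambda^q\bar\g^*$. The operators $\partial$ and $\db$ act
as the Chevalley differentials on the two factors. Since $\g=[\g,\g]$, the
differential is injective on $\g^*$. This proves (a).

The forms in $d\g^*$ vanish on $N$. Hence $\tau$ vanishes on
\[
d\g^*\otimes\Lambda^2\bar\g^*+\Lambda^2\g^*\otimes d\bar\g^* .
\]
This space contains the $(2,2)$-part of $d\gamma$ for each invariant 3-form
$\gamma$. Therefore $\int\gamma\wedge d\Omega=0$ for all such $\gamma$, and
$d\Omega=0$. By Whitehead's lemma $H^2(\g)=0$, the same space contains all closed
invariant $(2,2)$-forms. Thus $\langle T,\Omega\rangle=\tau(\Av(T))=0$.\epf

For a simple factor $G_i$ of $G$, we denote its Lie algebra by $\g_i$, and the
product of the remaining factors by $G^i$. If $\Gamma$ projects densely to $G_i$,
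then all orbits of $G^i$ in $M$ are dense, since $\Gamma gG^i=\Gamma G^ig$.

Results on subvarieties of the following type are well known (\cite{HM},
\cite{HW}). We include the short proof by averaging.

\begin{corollary}\label{codim}
Let $\Gamma$ be of higher rank. Then every proper closed analytic subset of $M$
has codimension at least three.
\end{corollary}

\pf The integration current of a hypersurface would have non-zero average,
contrary to Proposition \ref{average} (a).

Let $Y$ be irreducible of codimension two. At a smooth point, choose a basis
$\xi,\xi'\in\g^*$ of its conormal space. The restriction of $\Omega$ to $Y$ at
this point is a positive multiple of $\sum_\nu|(\xi\wedge\xi')(\nu)|^2$ times the
volume form. Since $\int_Y\Omega=0$, the form $\xi\wedge\xi'$ vanishes on $N$.
Hence it equals $(x,y)\mapsto\lambda([x,y])$ for some $\lambda\in\g^*$. If
$z\in\g$ corresponds to $\lambda$ under the Killing form, then $\ad z$ has rank
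two.

In a simple Lie algebra, the elements $z$ with $\operatorname{rk}\ad z\leq2$ form
a closed invariant cone. If this cone is non-zero, it contains a highest root
vector, by Borel's fixed point theorem. For a highest root vector the rank of
$\ad z$ exceeds two, unless the algebra is $\mathfrak{sl}_2$. It follows that our
$z$ lies in a single factor $\g_i\cong\mathfrak{sl}_2$, and $\xi,\xi'\in\g_i^*$.
The index $i$ is constant on the smooth locus of $Y$, which is connected. Thus
$Y$ is invariant under $G^i$. This is impossible, as the orbits of $G^i$ are
dense.\epf

\section{Curvature forms on a semisimple Lie algebra}

\subsection{A quadratic form on Hermitian matrices}

Let $A_m$ be the real skew matrix $(c_{abm})_{a,b}$. Thus $A_m=-\ad e_m$. By
\eqref{norm}, the $A_m$ are orthonormal for the product
$\langle s,t\rangle=\sum s_{ab}t_{ab}$, and $\sum A_m^2=-\Id$. For a Hermitian
$n\times n$ matrix $\alpha$, define
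\begin{equation}\label{q}
q(\alpha)=\tr(\alpha^2)-(\tr\alpha)^2
+2\sum_{a,b,c,d,m}c_{abm}c_{cdm}\,\alpha_{ac}\alpha_{bd}.
\end{equation}
We divide matrices into blocks according to the decomposition
$\g=\bigoplus\g_i$.

\begin{proposition}\label{algebra}
If $\tr\alpha=0$, then $q(\alpha)\geq0$. If moreover $q(\alpha)=0$, then $\alpha$
is block diagonal, and its block on each factor $\g_i\not\cong\mathfrak{sl}_2$ is
a linear combination of the $A_m$.
\end{proposition}

\pf Put $\Phi(\alpha)=-\sum_mA_m\alpha A_m$, so that
$\Phi(\alpha)_{ac}=\sum c_{abm}c_{cdm}\alpha_{bd}$. The operator $\Phi$ preserves
symmetric matrices and skew matrices. Write $\alpha=s+\ii t$, with $s$ real
symmetric and $t$ real skew. Then
\[
q(\alpha)=\big(|s|^2+2\langle\Phi s,s\rangle\big)
+\big(|t|^2-2\langle\Phi t,t\rangle\big).
\]

Contract the Jacobi identity
$\sum_m(c_{abm}c_{cdm}+c_{bcm}c_{adm}+c_{cam}c_{bdm})=0$ with $t_{bd}$. The first
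two terms each give $\Phi(t)_{ac}$, and we obtain
$2\Phi(t)=\sum_m\langle A_m,t\rangle A_m$. Hence the second bracket is the squared
distance from $t$ to the span of the $A_m$.

The operator $\Phi$ kills the off-diagonal blocks of $s$ and preserves each
diagonal block. So we may estimate the first bracket on a single simple factor.
The Casimir operator acts on matrices by
\[
s\longmapsto-\sum_m[A_m,[A_m,s]]=2s-2\Phi(s).
\]
Let $\beta_0$ be the highest root, $\delta$ half the sum of the positive roots,
and $(\ ,\ )$ the product induced by the Killing form. On the irreducible module
of highest weight $\lambda$, the Casimir operator equals
$(\lambda,\lambda+2\delta)$. It equals 1 on the adjoint module. Its largest
eigenvalue on $\g_i\otimes\g_i$ is therefore
\[
(2\beta_0,2\beta_0+2\delta)=2+2(\beta_0,\beta_0).
\]
Consequently,
\[
|s|^2+2\langle\Phi s,s\rangle\geq\big(1-2(\beta_0,\beta_0)\big)|s|^2 .
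\]
The Killing square of the coroot $\beta_0^\vee$ is
\[
\frac{4}{(\beta_0,\beta_0)}=\sum_{\beta}\beta(\beta_0^\vee)^2\geq8,
\]
where the sum is over all roots. Equality holds only if all roots other than
$\pm\beta_0$ are orthogonal to $\beta_0$, that is, for $\mathfrak{sl}_2$. Thus
$1-2(\beta_0,\beta_0)$ is zero for $\mathfrak{sl}_2$, and positive for all other
simple algebras.\epf

\subsection{Holomorphic connections}

Let $(E,h)$ be a holomorphic Hermitian bundle on an open subset of $M$. Let $D_a$
and $\bar D_a$ be the derivatives along $Z_a$ and $\bar Z_a$ given by the Chern
connection, on $E$ and on $\End E$. The curvature is
\[
\Theta=\sum\Theta_{ab}\,\theta^a\wedge\bar\theta^b,\qquad
\Theta_{ab}=[D_a,\bar D_b],\qquad \Theta_{ab}^*=\Theta_{ba}.
\]
Since $\Theta$ has type $(1,1)$, we have $[D_a,D_b]=\sum c_{abm}D_m$ and
$[\bar D_a,\bar D_b]=\sum c_{abm}\bar D_m$. The Jacobi identity for these
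operators gives
\begin{equation}\label{bianchi}
\bar D_b\Theta_{ac}-\bar D_c\Theta_{ab}=\sum_mc_{bcm}\Theta_{am}.
\end{equation}

\begin{definition}
The {\bf mean curvature} of $h$ is $K=\Lambda\ii\Theta=\sum_a\Theta_{aa}$. In this
paper, $h$ is called {\bf Hermitian-Einstein} if $K=0$.
\end{definition}

\begin{theorem}\label{null}
Let $\Gamma$ be of higher rank, $S\subset M$ a proper closed analytic subset, and
$(E,h)$ a Hermitian-Einstein bundle on $U=M\setminus S$. Then
$\tau(\tr\Theta\wedge\Theta)\geq0$ at each point. If this function vanishes
identically, then $E$ has a holomorphic connection.
\end{theorem}

\pf The form $\Psi=\tr\Theta\wedge\Theta$ has components
\[
\Psi(Z_a,Z_b,\bar Z_c,\bar Z_d)=2\tr(\Theta_{ad}\Theta_{bc}-\Theta_{ac}\Theta_{bd}).
\]
Its trace over the whole of $\Lambda^2\g$ is
$\sum_{a,b}\tr(\Theta_{ab}\Theta_{ba})-\tr K^2$. By \eqref{norm}, the vectors
$\sqrt2\sum_{a<b}c_{abm}\,e_a\wedge e_b$ form an orthonormal basis of $N^\perp$.
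So the trace of $\Psi$ over $N^\perp$ is
$-2\sum c_{abm}c_{cdm}\tr(\Theta_{ac}\Theta_{bd})$.

At a given point, write $\Theta_{ab}=\sum_\mu\alpha^\mu_{ab}T_\mu$, where $T_\mu$
is an orthonormal basis of the Hermitian endomorphisms of $E$. The matrices
$\alpha^\mu$ are Hermitian, and they are traceless because $K=0$. Subtracting the
two traces, we get
\[
\tau(\Psi)=\sum_\mu q(\alpha^\mu)\geq0 .
\]

Suppose now that $\tau(\Psi)\equiv0$. By Proposition \ref{algebra},
$\Theta_{ab}=0$ whenever $e_a$ and $e_b$ lie in different factors. It suffices to
find smooth sections $u_a$ of $\End E$ such that
\begin{equation}\label{goal}
\Theta_{ab}=\bar D_bu_a\quad\text{for all }a,b.
\end{equation}
Indeed, the operators $D_a+u_a$ then commute with all $\bar D_b$, and so they
define a holomorphic connection. We construct the $u_a$ for $e_a$ in one factor
$\g_i$ at a time.

\smallskip

{\bf Case 1: $\g_i\not\cong\mathfrak{sl}_2$.} Extend the notation
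$\Theta_{ab}$, $\bar D_b$ by linearity to arbitrary elements of $\mathfrak k$. By
Proposition \ref{algebra}, there is a linear map $\varphi$ from $\mathfrak k$ to
the smooth sections of $\End E$, vanishing on the factors other than $\g_i$, such
that $\Theta_{xy}=\varphi([x,y])$ for $x\in\mathfrak k\cap\g_i$ and all $y$.
Equation \eqref{bianchi} becomes
\[
\bar D_y\varphi([x,z])-\bar D_z\varphi([x,y])=\varphi([x,[y,z]]).
\]
This holds for all $x,y,z\in\mathfrak k$, since both sides vanish when $x$ lies in
another factor. Put
\[
w(x,y,z)=\bar D_y\varphi([x,z])+\varphi([[x,z],y]).
\]
The previous equation and the Jacobi identity show that $w$ is symmetric in
$y,z$. It is also skew in $x,z$. A trilinear map with these two symmetries is
zero. As $\mathfrak k=[\mathfrak k,\mathfrak k]$, we obtain
$\bar D_y\varphi(x)=-\varphi([x,y])$ for all $x,y$. Thus $u_a=-\varphi(e_a)$
satisfies \eqref{goal}.

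\smallskip

{\bf Case 2: $\g_i\cong\mathfrak{sl}_2$.} Let $\mathcal A$ be the space of smooth
sections of $\End E$ on $U$ which are killed by $D_j$ and $\bar D_j$ for all
$e_j\notin\g_i$. These are the sections parallel along the orbits of $G^i$. For
$x\in U$, the set of $g\in G^i$ with $xg\in U$ is the complement of a proper
analytic subset. Hence it is connected, and its image is dense in $M$. So a
section in $\mathcal A$ is determined by its value at $x$, and
$\dim\mathcal A<\infty$.

The mixed components of the curvature vanish. Therefore $D_j$ and $\bar D_j$
commute with $D_a$ and $\bar D_b$ for $e_a,e_b\in\g_i$, $e_j\notin\g_i$. It follows
that $\Theta_{ab}\in\mathcal A$, and that $e_b\mapsto\bar D_b$ is a representation
of $\g_i$ on $\mathcal A$. For fixed $a$, equation \eqref{bianchi} says that
$e_b\mapsto\Theta_{ab}$ is a 1-cocycle of $\g_i$ with values in $\mathcal A$. By
Whitehead's lemma, it is the coboundary of some $u_a\in\mathcal A$. This gives
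\eqref{goal} for $e_b\in\g_i$. For the other $b$, both sides of \eqref{goal} are
zero.\epf

The next statement is known (\cite{Win}, \cite{Bis}).

\begin{claim}\label{levi}
A holomorphic principal bundle $P$ on $M$ which has a holomorphic connection also
has a flat one. In particular, a vector bundle with a holomorphic connection is
flat.
\end{claim}

\pf Consider the holomorphic vector fields on $P$ which are invariant under the
structure group and project to linear combinations of the $Z_a$. They form a Lie
algebra, which is an extension of $\g$ by the finite-dimensional algebra
$H^0(M,\ad P)$. By Levi's theorem this extension splits. The image of a splitting
spans an integrable horizontal distribution.\epf

\section{Hermitian-Einstein metrics on reflexive sheaves}

To use Theorem \ref{null}, we need Hermitian-Einstein metrics. For stable vector
bundles they are provided by the theorem of Li and Yau (\cite{LY}). However, a
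subsheaf of a vector bundle may a priori be singular, and the theorem of Bando and
Siu on reflexive sheaves (\cite{BS}) assumes a K\"ahler metric. We therefore prove
the statement that we need. The argument of Subsection \ref{sub:existence} follows
Uhlenbeck and Yau (\cite{UY}) and Simpson (\cite{Sim}), and uses an exhaustion by
Dirichlet problems as in \cite{Moc}.

Throughout this section, $\cF$ is a reflexive sheaf of rank $r$ on $M$. It is
locally free outside an analytic set of codimension at least three. Let $S$ be the
union of this set with one point, and $U=M\setminus S$. The letter $C$ denotes
various positive constants.

\subsection{The reference metric}

\begin{claim}\label{reference}
There are a smooth function $\psi\leq-1$ on $U$ and a Hermitian metric $h_0$ on
$\cF|_U$, with curvature $\Theta_0$ and mean curvature $K_0$, such that:
\begin{enumerate}
\item[(a)] $\psi$ is quasi-plurisubharmonic on $M$, tends to $-\infty$ along $S$,
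and satisfies $|\psi|\leq C(1+|\log\dist(\cdot,S)|)$;
\item[(b)] $\tr K_0=0$, and $|\Theta_0|+|K_0|\leq C+\Delta\psi$ on $U$;
\item[(c)] $e^{-\sigma_0\psi}|K_0|$ is integrable for some $0<\sigma_0\leq1$;
\item[(d)] $\tau(\tr\Theta_0\wedge\Theta_0)$ is integrable, and its integral is zero.
\end{enumerate}
\end{claim}

\pf By Hironaka's theorem, there is a composition $\pi:\tilde M\to M$ of blow-ups
with smooth centers over $S$ such that $\pi^{-1}(S)$ is a divisor with simple normal
crossings and $\tilde\cF=\pi^*\cF/\text{torsion}$ is locally free (compare
\cite{BS}). As for any such sequence of blow-ups, there are an effective divisor $Y$
with support $\pi^{-1}(S)$ and a metric on $\cO(Y)$ whose curvature form is smaller
than $C\pi^*\omega$. Let $\psi$ be the logarithm of the squared norm of the
canonical section of $\cO(Y)$, normalized so that $\psi\leq-1$. Then the form
\[
\eta=C\omega+\ii\partial\db\psi
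\]
extends from $U$ to a smooth positive definite form on $\tilde M$. Property (a)
follows, because $\pi$ is Lipschitz and the norm of the section is bounded below by
a multiple of a power of the distance to $Y$.

By Proposition \ref{average} (a), the mean curvature of any metric on the line
bundle $\det\cF$ has integral zero. Solving a Poisson equation, we obtain a metric
on $\det\cF$ with mean curvature zero. Take a smooth metric $\tilde h$ on
$\tilde\cF$, and define $f$ on $U$ by requiring that $h_0=e^f\tilde h$ induce this
metric on $\det\cF$. Then $\tr K_0=0$.

The bundles $\det\tilde\cF$ and $\pi^*\det\cF$ differ by a divisor supported in $Y$.
Hence $\partial\db f$ extends smoothly to $\tilde M$, and so does $\Theta_0$, as a
form with values in $\End\tilde\cF$. This gives $|\Theta_0|\leq C\Lambda\eta$. After
multiplying $\psi$ by a large constant, we get (b).

The form $\Lambda\eta\,dv$ is smooth on $\tilde M$, and $e^{-\sigma\psi}$ is
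integrable on $\tilde M$ for small $\sigma>0$. This proves (c). Finally,
$\tr\Theta_0\wedge\Theta_0$ is a smooth closed form on $\tilde M$, and (d) is
Proposition \ref{average} (b) applied to its direct image.\epf

\subsection{Existence of the metric}\label{sub:existence}

We use two known results. Neither of them requires a K\"ahler metric.

\begin{theorem}\label{dirichlet}
(\cite{Don}; \cite{Zha} for Hermitian manifolds) Let $E$ be a holomorphic vector
bundle on a compact connected Hermitian manifold with non-empty smooth boundary.
Every smooth metric on the restriction of $E$ to the boundary extends to a smooth
metric on $E$ with mean curvature zero.
\end{theorem}

\begin{theorem}\label{weak}
(\cite{UY}; see also \cite{LT}, \cite{Pop}) Let $E$ be a holomorphic Hermitian bundle
on a complex manifold, and $p$ a section of $\End E$ of class $W^{1,2}_{\rm loc}$ with
$p=p^2=p^*$ and $(\Id-p)\db p=0$. Then $p$ is almost everywhere the orthogonal
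projection onto a coherent subsheaf of $E$.
\end{theorem}

We also need the standard interior estimate, and include its proof.

\begin{claim}\label{interior}
Let $H_k$ be the matrices of Hermitian-Einstein metrics in a fixed holomorphic frame
over a coordinate ball. If $H_k$ and $H_k^{-1}$ are uniformly bounded, then all
derivatives of $H_k$ are uniformly bounded on smaller balls.
\end{claim}

\pf The Hermitian-Einstein equation reads
\[
\Delta H=\sum_a(\bar Z_aH)H^{-1}(Z_aH).
\]
By elliptic regularity, it suffices to bound the gradient. Suppose this fails on some
smaller ball. Choose a point maximizing the product of $|\nabla H_k|$ and the distance
to the boundary of a slightly larger ball, and rescale around this point to make the
gradient equal to one there. The rescaled gradients are at most two on balls of radius
tending to infinity. By elliptic estimates, a subsequence converges in $C^1_{\rm loc}$
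to a non-constant solution $H$ of the constant coefficient equation on $\C^n$, with
$H$ and $H^{-1}$ bounded.

The equation shows that the Hermitian matrices $\Delta H$ and $\Delta(H^{-1})$ are
semipositive. The means of a bounded subharmonic function over large concentric balls
converge to its supremum. Hence the means of $H$ converge to a matrix
$H_\infty\geq H$, and the means of $|H-H_\infty|$ tend to zero. Then the means of
$H^{-1}$ converge to $H_\infty^{-1}$, and the same argument gives
$H^{-1}\leq H_\infty^{-1}$. Thus $H=H_\infty$, a contradiction.\epf

\begin{proposition}\label{existence}
If $\cF$ is irreducible, then $\cF|_U$ has a Hermitian-Einstein metric $h=h_0e^s$ with
$|s|\leq C|\psi|$.
\end{proposition}

\pf Let $U_j=\{\psi>-t_j\}$, where $-t_j$ are regular values of $\psi$ tending to
$-\infty$. Theorem \ref{dirichlet}, applied to each component, gives Hermitian-Einstein
metrics $h_0H_j$ on $\overline U_j$ with $H_j=\Id$ on the boundary. Since $\tr K_0=0$,
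the function $\log\det H_j$ is harmonic, hence zero. Therefore $\tr H_j^\sigma\geq r$
for $\sigma>0$, with equality on the boundary.

Let $\partial_0$ be the $(1,0)$-part of the Chern connection of $h_0$. The curvature of
$h_0H$ is $\Theta_0+\db(H^{-1}\partial_0H)$. When $h_0H$ is Hermitian-Einstein, we have
the pointwise inequalities (\cite[Lemma 3.1]{Sim}, \cite[Lemma 4.1]{UY})
\begin{align}
\Delta\log\tr H&\geq-|K_0|,\label{in1}\\
\sigma^{-1}\Delta\tr H^\sigma&\geq|H^{-\sigma/2}\partial_0(H^\sigma)|^2-|K_0|\tr H^\sigma,
\qquad 0<\sigma\leq1.\label{in2}
\end{align}
Their proofs use only the above formula for the curvature and the definition
$\Delta=\Lambda\ii\partial\db$.

Extend $H_j$ by $\Id$ to all of $U$. The function $\log(\tr H_j/r)$ is non-negative on
$U_j$ and zero on its boundary, so \eqref{in1} remains true on $U$ in the sense of
distributions. By Claim \ref{reference} (a), (b), the functions
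\[
v_j=\log(\tr H_j/r)+\psi
\]
satisfy $\Delta v_j\geq-C$ on $M$, with $C$ independent of $j$. Put $m_j=\max v_j$. The
definition of $m_j$ and Green's formula give
\begin{equation}\label{green}
\tr H_j\leq re^{m_j-\psi},\qquad\int_M(m_j-v_j)\,dv\leq C.
\end{equation}

Suppose that a subsequence of $m_j$ is bounded above. Since $\det H_j=1$, we then have
$|\log H_j|\leq C|\psi|$ along this subsequence. By Claim \ref{interior}, a further
subsequence converges smoothly on compact subsets of $U$, and the limit is the required
metric.

It remains to exclude the case $m_j\to\infty$. Put $B_j=e^{-m_j}H_j$, so that
$\tr B_j\leq re^{-\psi}$. Multiply \eqref{in2} by $e^{-\sigma m_j}$ and integrate over
$U_j$. The left side has non-positive integral, because $\tr H_j^\sigma$ attains its
minimum at every boundary point. By Claim \ref{reference} (c), we obtain
\begin{equation}\label{energy}
\int_{U_j}|B_j^{-\sigma/2}\partial_0(B_j^\sigma)|^2\,dv\leq C
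\qquad\text{for all $j$ and all }0<\sigma\leq\sigma_0 .
\end{equation}
On a compact subset of $U$, the self-adjoint sections $B_j^\sigma$ are thus bounded in
$L^\infty$ and in $W^{1,2}$, uniformly in $j$ and $\sigma$. Passing to a subsequence, we
may assume that $B_j\to B$ almost everywhere. Then $B_j^\sigma\to B^\sigma$ weakly in
$W^{1,2}_{\rm loc}$. As $\sigma\to0$, the sections $B^\sigma$ converge almost
everywhere, and weakly in $W^{1,2}_{\rm loc}$, to $\Id-p$, where $p$ is the orthogonal
projection onto $\ker B$.

We have $\det B=0$, because $\det B_j=e^{-rm_j}$. By \eqref{green} and Fatou's lemma,
$\tr B>0$ almost everywhere. Hence $0<\operatorname{rk}p<r$ almost everywhere.

For $\eps>0$, let $f_\eps(x)=\max(0,1-x/\eps)$. Then
$f_\eps(x)\leq\eps^{\sigma/2}x^{-\sigma/2}$ for $x>0$. By \eqref{energy}, the
$L^2$-norm of $f_\eps(B_j)\,\partial_0(B_j^\sigma)$ is at most $C\eps^{\sigma/2}$.
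Letting first $j\to\infty$ and then $\eps\to0$, we get $p\,\partial_0(B^\sigma)=0$.
Letting $\sigma\to0$, we get $p\,\partial_0p=0$. The adjoint equation is $(\db p)p=0$.
Since $p=p^2$, it implies $(\Id-p)\db p=0$.

By Theorem \ref{weak}, $p$ defines a coherent subsheaf of $\cF|_U$ of rank $r'$, with
$0<r'<r$. Near a point of $S$, embed $\cF$ in $\cO^l$. Our subsheaf gives a meromorphic
map to the Grassmannian of $r'$-planes in $\C^l$. This map extends across $S$ by Levi's
extension theorem. The sections of $\cF$ whose exterior product with its Pl\"ucker
vector is zero form a coherent subsheaf of rank $r'$, and these local subsheaves glue.
This contradicts the irreducibility of $\cF$.\epf

\subsection{Averaging the second Chern form}\label{sub:averaging}

If $h$ were smooth on all of $M$, the next statement would follow at once from
Proposition \ref{average} (b) and Theorem \ref{null}. We have to check that $S$ makes no
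contribution to the average.

\begin{proposition}\label{vanishing}
Let $\Gamma$ be of higher rank, $\cF$ irreducible, and $\Theta$ the curvature of the
metric $h$ from Proposition \ref{existence}. Then $\tau(\tr\Theta\wedge\Theta)=0$ on $U$.
\end{proposition}

\pf We use the Bott-Chern transgression along the path $h_t=h_0e^{ts}$. Let $\Theta_t$ be
the curvature of $h_t$, and $\partial_t$ the $(1,0)$-part of its Chern connection. Then
$\frac{d}{dt}\Theta_t=\db\partial_ts$. Since $s$ is self-adjoint for $h_t$, the
$(1,1)$-form $P_t=\ii\tr(\partial_ts\wedge\db s)$ is semipositive. The Bianchi identity
and the Leibniz rule give
\[
\frac{d}{dt}\tr\Theta_t\wedge\Theta_t=2\,\db\partial\tr(s\Theta_t),\qquad
\frac{d}{dt}\,\ii\tr(s\Theta_t)=P_t-\frac12\,\ii\partial\db\tr s^2 .
\]
Put $P=\int_0^1P_t\,dt$ and $R=\ii\tr(s\Theta_0)+\int_0^1(1-t)P_t\,dt$. Integrating these
equations, and using that $h$ has mean curvature zero, we obtain
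\begin{align}
\tr\Theta\wedge\Theta-\tr\Theta_0\wedge\Theta_0&=2\ii\partial\db R,\label{bc1}\\
\Lambda P&=\tfrac12\Delta\tr s^2-\tr(sK_0).\label{bc2}
\end{align}
A semipositive form is bounded by its trace, so $|R|\leq C(|s||\Theta_0|+\Lambda P)$.

For small $\eps>0$, choose smooth functions $\chi_\eps,\zeta_\eps:M\to[0,1]$ with second
derivatives of size $O(\eps^{-2})$, as follows. The function $\chi_\eps$ is 0 where
$\dist(\cdot,S)\leq2\eps$ and 1 where $\dist(\cdot,S)\geq3\eps$. The function
$\zeta_\eps$ is 1 where $2\eps\leq\dist(\cdot,S)\leq3\eps$, and is supported where
$\eps\leq\dist(\cdot,S)\leq4\eps$.

Since $S$ is a compact analytic set of codimension at least three, the support of
$\zeta_\eps$ has volume $O(\eps^6)$. On this support, $|\psi|$ and $|s|$ are
$O(|\log\eps|)$. Claim \ref{reference} (b) and integration by parts give
\[
\int\zeta_\eps(|\Theta_0|+|K_0|)\,dv
\leq C\int\zeta_\eps\,dv+\int\psi\,\Delta\zeta_\eps\,dv=O(\eps^4|\log\eps|).
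\]
In the same way, \eqref{bc2} gives $\int\zeta_\eps\Lambda P\,dv=O(\eps^4\log^2\eps)$.
Hence $\int\zeta_\eps|R|\,dv=O(\eps^4\log^2\eps)$. The form $\Omega$ is closed and of pure
type, so \eqref{bc1} implies
\[
\int\chi_\eps\,(\tr\Theta\wedge\Theta-\tr\Theta_0\wedge\Theta_0)\wedge\Omega
=2\int R\wedge\ii\partial\db\chi_\eps\wedge\Omega=O(\eps^2\log^2\eps).
\]
Together with Claim \ref{reference} (d), this shows that
$\int\chi_\eps\,\tau(\tr\Theta\wedge\Theta)\,dv\to0$. The integrand is non-negative by
Theorem \ref{null}, and Fatou's lemma finishes the proof.\epf

\begin{corollary}\label{irreducible}
Let $\Gamma$ be of higher rank. Then every irreducible reflexive sheaf $\cF$ on $M$ is a
flat vector bundle.
\end{corollary}

\pf By Proposition \ref{vanishing} and Theorem \ref{null}, $\cF|_U$ has a holomorphic
connection. Local sections of a reflexive sheaf extend uniquely across $S$, so the
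connection extends to $\cF$. A coherent sheaf with a connection is locally free, because
its Fitting ideals are stable under all derivations. Now apply Claim \ref{levi}.\epf

The last ingredient is a vanishing theorem for flat bundles. It is obtained by the method
of \cite{Akh} and \cite{Ghys}.

\begin{claim}\label{flatH1}
Let $\Gamma$ be of higher rank. Then $H^1(M,E_\rho)=0$ for every representation
$\rho:\Gamma\to GL(V)$.
\end{claim}

\pf Since $G$ is Stein, $H^1(M,E_\rho)=H^1(\Gamma,\cO(G)\otimes V)$. The group $\Gamma$ is
finitely generated, so the cocycles form a Fr\'echet space. The coboundaries are the image
of a continuous map of Fr\'echet spaces and have finite codimension. Hence they form a
closed subspace.

A maximal compact subgroup of $G$ acts on the cocycles by right translations, and its
finite vectors are dense. The isotypic components of $\cO(G)$ for this action are
finite-dimensional spaces of matrix coefficients, and they are stable under $\Gamma$. Thus
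a finite vector is a cocycle with values in a finite-dimensional representation of
$\Gamma$. It is a coboundary by Theorem \ref{margulis}.\epf

\pfof{Theorem \ref{structure}} We argue by induction on the rank of a reflexive sheaf
$\cF\neq0$. Let $E\subset\cF$ be a saturated subsheaf of the smallest positive rank. It is
reflexive and irreducible, hence a flat bundle by Corollary \ref{irreducible}. The quotient
$Q=\cF/E$ is torsion-free. By induction, $Q^{**}$ is a direct sum of irreducible flat
bundles.

Let $S'$ be the set where $Q$ is not locally free. It has codimension at least three by
Corollary \ref{codim}. On $M\setminus S'$, the sheaf $\cF$ is an extension of $Q^{**}$ by
$E$. Removing an analytic set of codimension at least three does not change the first
cohomology of a vector bundle (Scheja, \cite{Sch}). So the class of this extension lies in
\[
H^1(M\setminus S',Q^*\otimes E)=H^1(M,Q^*\otimes E),
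\]
which is zero by Claim \ref{flatH1}. Thus $\cF\cong E\oplus Q^{**}$ on $M\setminus S'$.
Both sheaves are reflexive, so the isomorphism extends to $M$.

In particular, every vector bundle is flat, and the vanishing of $H^1$ follows from Claim
\ref{flatH1}.\epf

\pfof{Theorem \ref{main}} The implication (i) $\Rightarrow$ (ii) is contained in Theorem
\ref{structure}, and (ii) $\Rightarrow$ (iii) holds because flat bundles are homogeneous.
If (i) fails, a non-homogeneous bundle is given by Proposition \ref{serre} below.\epf

\section{Examples}

In this section we show that the rank assumption cannot be dropped, and that flat
connections in Theorem \ref{main} cannot always be chosen unitary.

\subsection{Quotients of $SL(2,\C)$}

For $\g=\mathfrak{sl}_2$ the bracket $\Lambda^2\g\to\g$ is bijective. Thus $\Omega=0$, and
averaging imposes no condition on the curvature. In fact, there are subvarieties of
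codimension two, and Serre's construction applies to them.

\begin{proposition}\label{serre}
If $\Gamma$ is not of higher rank, then $M$ carries a non-homogeneous holomorphic vector
bundle of rank two.
\end{proposition}

\pf Assume first that $G=SL(2,\C)$. Let $T\cong\C^*$ be the centralizer of a loxodromic
element of $\Gamma$. Then $Y_0=(\Gamma\cap T)\backslash T$ is an elliptic curve in $M$. The
determinant of its normal bundle is trivial, by adjunction. Two translates $Y_0g$ and
$Y_0g'$ meet only if $g'g^{-1}$ lies in $T\Gamma T$, a set of measure zero. So we can choose
pairwise disjoint translates $Y_1,\dots,Y_k$ with $k>\dim H^2(M,\cO)$.

For a union $Y$ of some of these curves, there is an exact sequence
\[
\operatorname{Ext}^1(\mathcal I_Y,\cO)\longrightarrow H^0(Y,\det N_Y)
\longrightarrow H^2(M,\cO),
\]
whose last map is the sum of the corresponding maps for the components. For
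$Y=\bigcup Y_i$, this map has a non-zero kernel. Take a non-zero element of the kernel, and
remove from $Y$ the components on which it vanishes. We obtain a nowhere vanishing section
of $\det N_Y$ which lifts to an extension
\[
0\longrightarrow\cO\longrightarrow E\longrightarrow\mathcal I_Y\longrightarrow0 .
\]
By Serre's criterion $E$ is locally free (\cite[Chapter I, \S5]{OSS}). The space $H^0(M,E)$
is spanned by one section, whose zero set is $Y$. If $E$ were homogeneous, $Y$ would be
invariant under $G$, which is absurd.

In general, $\Gamma$ projects onto a cocompact lattice $\Gamma_1$ in a factor $SL(2,\C)$.
This gives an equivariant holomorphic fibration $f:M\to\Gamma_1\backslash SL(2,\C)$ with
compact connected fibers. The sections of $f^*E$ are pulled back from $E$, and the same
argument applies.\epf

We do not classify the vector bundles in this case.

\subsection{Antiholomorphic representations}

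\begin{example}\label{anti}
Let $\Gamma$ be of higher rank, $V$ a non-trivial irreducible holomorphic representation of
$G$, and $\rho=\bar V|_\Gamma$. We claim that $E_\rho$ is irreducible and has no unitary flat
connection.

Suppose that an irreducible holomorphic representation $W$ of $G$ occurs in
$H^0(M,\End E_\rho)$. Then there is a non-zero $\Gamma$-equivariant map
$W\otimes\bar V\to\bar V$. Both sides are irreducible representations of $G$ viewed as a real
group, and they remain irreducible on $\Gamma$ by Borel's density theorem. Hence $W$ is
trivial, and it occurs once. So $E_\rho$ has only scalar endomorphisms, and it is irreducible
by Theorem \ref{structure}. By Corollary \ref{classification}, $\rho$ is the only
representation which defines $E_\rho$, and $\rho$ is unbounded.

The Hermitian-Einstein metric on $E_\rho$ therefore has non-zero curvature. This explains why
the form $q$ of Proposition \ref{algebra} is only semidefinite on traceless matrices.
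\end{example}

\end{document}
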